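\documentclass[oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hc}{\mathbf H^n_\C}
\newcommand{\NN}{\mathbf N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
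\theoremstyle{definition}
\newtheorem{rk}[theo]{Remark}

\title{General type for all ball quotients of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that there is an absolute constant $N$ such that, for $n\ge N$, the quotient of complex hyperbolic $n$-space by any lattice in $PU(n,1)$ is a variety of general type.
The lattice may have torsion and cusps, and it need not be arithmetic.
The quotients found by Deligne, Mostow and Thurston are unirational, and the theorem shows that no construction can give such quotients in arbitrarily large dimension.
In particular, the dimension of a ball quotient with a free algebra of automorphic forms is bounded, a complex counterpart of the theorems of Vinberg and Prokhorov on hyperbolic Coxeter polyhedra.
We also determine the volume of the canonical class in terms of the orbifold Euler characteristic, up to a relative error which is exponentially small in $n$.
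\end{abstract}

\section{Introduction}\label{sec:intro}

Deligne and Mostow, in \cite{DM} and \cite{Mos}, obtained lattices in $PU(n,1)$, for $n\le 9$, from hypergeometric functions, and Thurston in \cite{Thu} recovered them from flat cone metrics on the sphere.
In both descriptions the quotient of complex hyperbolic space is birational to a space of configurations of points on the sphere, modulo a finite group.
In dimension two these quotients are known in great detail.
Parker in \cite{Par}, Boadi and Parker in \cite{BP} and Pasquinelli in \cite{Pas1} and \cite{Pas2} built fundamental polyhedra for them, from which one reads the elliptic elements, their fixed loci and the orbifold Euler characteristic.

The same pattern has been found many times since.
Couwenberg, Heckman and Looijenga in \cite{CHL} replaced configuration spaces by complements of hyperplane arrangements, and Allcock, Carlson and Toledo in \cite{ACT} treated the moduli space of cubic threefolds, which has dimension 10.
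Each time one starts from a unirational variety and recognises it as a ball quotient.
This is also a main source of non-arithmetic lattices (see \cite{Der} and \cite{Yu}), and one would like to know whether it can go on in every dimension.

In real hyperbolic space the corresponding explicit construction uses Coxeter polyhedra, and Vinberg in \cite{Vin} and Prokhorov in \cite{Pro} proved that it stops: there are no Coxeter polyhedra of finite volume in large dimension.
In complex geometry the role of the polyhedron is played by a quotient which is a weighted projective space or, more generally, a uniruled variety.
So we are asking about the Kodaira dimension of ball quotients.

Two kinds of results are known.
For torsion-free lattices with unipotent cusp groups, Bakker and Tsimerman proved in \cite{BT} that the toroidal compactification has ample canonical class when $n\ge6$.
This says nothing about the examples above, which owe their unirationality to torsion.
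For lattices with torsion, the known results follow the arithmetic method developed by Tai in \cite{Tai} for Siegel varieties, and by Gritsenko, Hulek and Sankaran in \cite{GHS} and Ma in \cite{Ma} for orthogonal ones.
For unitary groups over imaginary quadratic fields, Behrens in \cite{Beh} studied the singularities, Maeda in \cite{Mae} estimated the contribution of the mirrors, and Horinaga, Maeda and Yamauchi in \cite{HMY} proved general type in large even dimension, under conditions on the field.
These arguments use volume formulas and the arithmetic of Hermitian lattices.
Such tools are not available for an arbitrary lattice: it is not even known whether the non-arithmetic ones form finitely many commensurability classes in a given dimension $n\ge 2$ (see \cite{Yu}).

In this paper we settle the question for all lattices at once.
We will prove (Theorem \ref{thm:main}) that \emph{there is an $N$ such that $\Gamma\backslash\hc$ is of general type for every $n\ge N$ and every lattice $\Gamma$ in $PU(n,1)$}.
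To our knowledge, no bound valid for all lattices was known even for the dimension in which the quotient can be a weighted projective space.

The proof uses no arithmetic.
An automorphic form gives a pluricanonical form on a smooth model of the quotient if it vanishes enough at the cusps and along the fixed loci of certain elliptic elements.
Counting such conditions is the method of \cite{Tai}, and comparing multiplicities with volumes of tubes goes back to Hwang and To in \cite{HT} (see also \cite{BT}).
Here we will see that the number of conditions is measured by the volume of explicit regions in which some element of $\Gamma$ moves points by $O(1/\sqrt n)$.
In large dimension, enlarging such a region by a fixed amount multiplies its volume by an exponential factor.
The main work is to show that the enlarged regions do not overlap enough to make up for this factor.
The Margulis lemma cannot be used for this, because its constants depend on $n$.

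More precisely, Section \ref{sec:general} describes the vanishing conditions and turns their number into a volume.

Section \ref{sec:small} studies the elements of a lattice which move a given point very little, with explicit control of the dependence on the dimension.

Section \ref{sec:mainthm} contains the main theorem and its consequences.
The proof is completed there by three volume estimates: one for the cusps, one for elliptic elements with a very small rotation angle, and one for the remaining elliptic elements.

\section{The general construction}\label{sec:general}

In this section $\Gamma$ is any lattice in $PU(n,1)$, with $n\ge2$, and $X=\Gamma\backslash\hc$.
We will reduce the construction of pluricanonical forms on $X$ to a volume estimate.
Throughout the paper, an \emph{absolute} constant is one that depends neither on $n$ nor on $\Gamma$.

\subsection{Elliptic elements and cusps}\label{sec:notation}

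Let $V=\C^{n+1}$ carry a Hermitian form $\langle\cdot,\cdot\rangle$ of signature $(n,1)$, so that $\hc$ is the set of negative lines.
For a point $x$ we will write $z$ for a lift with $\langle z,z\rangle=-1$.
The distance is given by $\cosh d(x,x')=|\langle z,z'\rangle|$, and the sectional curvature lies in $[-4,-1]$.
Let $L$ be the tautological line bundle, with the metric $-\langle\cdot,\cdot\rangle$, and let $\omega$ be its Chern form.
We measure volumes with $\omega^n/n!$, and similarly on complex subspaces, a point having volume 1.
With this normalisation the orbifold Euler characteristic is
\begin{equation}\label{eq:GB}
\chi(X)=(-1)^n(n+1)!\,\vol X.
\end{equation}

An elliptic element $g\neq1$ has a unique lift to $U(n,1)$ which fixes a negative vector.
We will always use this lift and also call it $g$.
Its eigenvalues different from 1 are $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_c}$, with $0<\theta_i<1$.
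We call the $\theta_i$ the \emph{exponents} of $g$, we call $c$ its \emph{rank}, and we put $\age(g)=\sum\theta_i$.
The age of a unitary matrix is defined in the same way.
We say that an elliptic element $g\ne1$ of $\Gamma$ is \emph{young} if $\age(g)<1$.

At a cusp $p$ we use Siegel coordinates, in which a point has a lift $(\tau,\zeta,1)$, with $\zeta\in\C^{n-1}$, of square norm $-2u$, where $u=\im\tau-|\zeta|^2/2$.
An element of the stabiliser $\Gamma_p$ preserves $u$ and acts on $\zeta$ by $\zeta\mapsto R\zeta+b$.
Its \emph{rotation part} $R$ is unitary and preserves a lattice in $\C^{n-1}$.
If the element is elliptic, then $R$ has the same eigenvalues different from 1 as the element itself.
The elements with $R=1$ are the \emph{translations}, and those with $R=1$ and $b=0$ are the \emph{vertical} ones.
The latter form a cyclic group, generated by $\tau\mapsto\tau+T_p$ for some $T_p>0$.

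\begin{lemma}\label{lemma:cryst}
There is an absolute integer $A\ge 1$ such that every rotation part $R$ satisfies the following.
\begin{itemize}
\item If all its eigenvalues are at distance less than $1$ from $1$, then $R=1$.
\item If $\age(R)<1$, then $R^A=1$.
\end{itemize}
\end{lemma}

\begin{proof}
The matrix $R$ has finite order and its real characteristic polynomial has integer coefficients.
Suppose that it has an eigenvalue of order $m>1$.
Then each primitive $m$-th root of unity $\xi$, or its conjugate, is an eigenvalue.
The product of the numbers $|1-\xi|$ is a positive integer, which gives the first point.
Moreover $\age(R)\ge\sum j/m$, where the sum is over the $j\le m/2$ prime to $m$.
This is at least $\varphi(m)^2/8m$, which tends to infinity with $m$.
So $m$ is bounded when $\age(R)<1$.
\end{proof}

We will write $\av(f)$ for the average over $X$ of a $\Gamma$-invariant function $f$.
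If $E=(E_i)$ is a family of measurable subsets of $\hc$, indexed equivariantly by a countable $\Gamma$-set, its \emph{mass} is
\begin{equation}\label{eq:mass}
\mass(E)=\av\Big(\sum_i\mathbf 1_{E_i}\Big)=\frac1{\vol X}\sum_{[i]}\vol(\Gamma_i\backslash E_i).
\end{equation}
The last sum is over the orbits of indices and $\Gamma_i$ is the stabiliser of $i$.
The mass does not change if we replace $\Gamma$ by a subgroup of finite index.

\subsection{Automorphic forms}\label{sec:forms}

Choose a neat normal subgroup $\Gamma'$ of finite index in the preimage of $\Gamma$ in $SU(n,1)$ (see \cite[Theorem 6.11]{Rag}).
It is torsion-free, it embeds in $\Gamma$, and its parabolic elements are unipotent.
Put $G=\Gamma/\Gamma'$ and $X'=\Gamma'\backslash\hc$.

We will use the following facts on the toroidal compactification $\overline X{}'$ of $X'$.
They are in \cite{AMRT} and \cite{Mum} for arithmetic lattices and in \cite{Mok} in general.
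It is a smooth projective variety on which $G$ acts.
The boundary $D$ is a disjoint union of abelian varieties $D_p$, one for each $\Gamma'$-orbit of cusps, with ample conormal bundles.
If $e_p$ is the index of the group of vertical translations of $\Gamma'_p$ in that of $\Gamma_p$, then $D_p$ has local equation $q=\exp(2\pi i\tau/e_pT_p)$.
The bundle $L$ extends to a nef and big line bundle, trivial on $D$, with local frame $(\tau,\zeta,1)$.
Finally
\[
K_{\overline X{}'}+D=(n+1)L\qquad\text{and}\qquad L^n=n!\,\vol X'.
\]

A \emph{cusp form of weight $w$} is a section of $wL-D$.
We see it as a $\Gamma'$-invariant holomorphic function $F$ on the cone of negative vectors, homogeneous of degree $-w$.
Among such functions, the cusp forms are those which are bounded on $\langle z,z\rangle=-1$, because the square norm of the local frame of $L$ grows like $\log|q|^{-1}$.
The space of cusp forms of weight $w$ has dimension $w^n\vol X'+O(w^{n-1})$.
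A form of weight $k(n+1)$ is the same as a $k$-canonical form, and $G$ acts on these.

\subsection{The vanishing conditions}\label{sec:conditions}

Let $g$ be young.
For $j\ge1$, let $N_j$ be the sum of the eigenspaces of $g$ whose exponent lies in $[2^{-j},2^{1-j})$, and let $V_0$ be the fixed space of $g$.
We obtain an orthogonal decomposition
\[
V=V_0\oplus\bigoplus_{j\in J}N_j,\qquad J=\{j\colon N_j\neq0\},
\]
in which the $N_j$ are positive definite.
We call $\NN=(N_j)_{j\in J}$ the \emph{splitting} of $g$.
Different elements can have the same splitting, and it will be important to count each splitting only once.
There are finitely many $\Gamma'$-orbits of splittings, since $\Gamma$ has finitely many conjugacy classes of elements of finite order.
We put $c_j=\dim N_j$, so that the rank is $c=\sum c_j$.
We write $Y\subset\hc$ for the fixed locus of $g$, which has dimension $d=n-c$.

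Write a vector as $y+\sum\nu_j$, with $y\in V_0$ and $\nu_j\in N_j$.
A cusp form $F$ has a Taylor expansion $F=\sum F_I$, where $I=(I_j)_{j\in J}$ and $F_I$ is a homogeneous polynomial of degree $I_j$ in each $\nu_j$.
Let $S_{w,k}$ be the space of cusp forms $F$ of weight $w$ such that
\begin{itemize}
\item[(E)] for the splitting of every young element, $F_I=0$ whenever $\sum 2^{-j}I_j<k$;
\item[(C)] for every cusp $p$, $F$ vanishes along $D_p$ to order at least $Ae_pk$.
\end{itemize}
These conditions are $\Gamma$-invariant, and
\begin{equation}\label{eq:mult}
S_{w,k}\cdot S_{w',k'}\subset S_{w+w',k+k'},\qquad S_{w,k}\cdot H^0(\overline X{}',w'L)\subset S_{w+w',k}.
\end{equation}

The next proposition is a form of the criterion of Reid and Tai (see \cite{Tai}).
We include the proof because reflections and cusps are allowed.

\begin{prop}\label{prop:extension}
A $G$-invariant element of $S_{k(n+1),k}$ defines a holomorphic $k$-canonical form on every smooth projective model $\widetilde X$ of $X$.
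\end{prop}

\begin{proof}
Call the form $s$ and take a prime divisor on $\widetilde X$.
Let $E$ be a divisor above it in the normalisation of $\widetilde X$ in the function field of $X'$.
The inertia group of $E$ in $G$ is cyclic, say of order $r$, and we need to prove that $\ord_E s\ge k(r-1)$.
By (C), $s$ is holomorphic on $\overline X{}'$, so we can assume that $r>1$.

Choose the generator $g$ of the inertia group which acts on the normal direction to $E$ by $e^{2\pi i/r}$.
A general point of $E$ maps to a point $P\in\overline X{}'$ fixed by $g$.
If $f$ is holomorphic near $P$ and $f\circ g=e^{2\pi i\theta}f$, with $0\le\theta<1$, then $\ord_Ef\equiv r\theta$ modulo $r$.
Hence $\ord_Ef\ge r\theta$.
We also recall that a wedge product of logarithmic differentials has at most a simple pole along $E$.

Suppose first that $P\in X'$.
Lift $g$ to an elliptic element of $\Gamma$ and take ball coordinates $z_1,\dots,z_n$ centred at $P$ in which $g$ is diagonal.
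Then $s=f\,(dz_1\wedge\dots\wedge dz_n)^k$ and
\[
\ord_E(dz_1\wedge\dots\wedge dz_n)\ge r\age(g)-1.
\]
This is enough if $\age(g)\ge1$.
If $g$ is young, then by (E) every monomial of $f$ has order at least $rk$ along $E$, and we are done again.

Now suppose that $P\in D_p$.
Lift $g$ to an element of $\Gamma_p$ which fixes the $\zeta$-coordinate of $P$, and centre the coordinates so that it acts by $\zeta\mapsto R\zeta$ with $R$ diagonal.
Then $s=f\,(dq/q\wedge d\zeta_1\wedge\dots\wedge d\zeta_{n-1})^k$, and the form in brackets has order at least $r\age(R)-1$.
This is enough if $\age(R)\ge1$.
Otherwise $g^A$ is a vertical translation by Lemma \ref{lemma:cryst}, so $r\le Ae_p$.
Since $\ord_Eq\ge1$, condition (C) gives $\ord_Ef\ge Ae_pk\ge rk$.
\end{proof}

\subsection{The regions}\label{sec:regions}

For a splitting $\NN$ and a point $x$ with lift $z=y+\sum\nu_j$, put $\mu_j(x)=\langle\nu_j,\nu_j\rangle$.
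If $\NN$ is the splitting of $g$, then $|e^{2\pi i\theta}-1|\le2\pi\theta$ gives
\begin{equation}\label{eq:displacement}
\cosh d(x,gx)=|1-\langle(g-1)z,z\rangle|\le1+4\pi\sum_j2^{-j}\mu_j(x).
\end{equation}
We define two families of regions, indexed by the splittings of young elements and by the cusps respectively:
\[
\mathcal R_\NN=\Big\{x\colon\sum_j2^{-j}\mu_j(x)<\frac1n\Big\},\qquad
\mathcal H_p=\Big\{x\colon u(x)>\frac{nT_p}{4\pi A}\Big\}.
\]

Let us compute their volumes.
If $\gamma\in\Gamma'$ sends one point of $Y$ to another, then $\gamma g\gamma^{-1}g^{-1}$ is an element of $\Gamma'$ with a fixed point, so it is trivial.
Hence the stabiliser of $Y$ in $\Gamma'$ is the centraliser of $g$, and it is also the stabiliser $\Gamma'_\NN$ of $\NN$.
Moreover, $Y'=\Gamma'_\NN\backslash Y$ is a component of the fixed locus of $g$ in $X'$.
So it is algebraic and has finite volume.

Up to a constant, the volume of $\hc$ is induced by the measure $\delta(\langle z,z\rangle+1)\,dz$ on $V$.
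Integrating first over $y$, where $\langle y,y\rangle=-1-\sum\mu_j$, we get
\begin{equation}\label{eq:tube}
\vol\big(\Gamma'_\NN\backslash\{x\colon(\mu_j(x))\in\Omega\}\big)
=\vol Y'\int_\Omega\Big(1+\sum\mu_j\Big)^d\prod_j\frac{\mu_j^{c_j-1}\,d\mu_j}{(c_j-1)!}.
\end{equation}
The constant is checked near $Y$, where a normal disc $\{\mu<a\}$ has $\omega$-area $a$.

At a cusp, put $t=4\pi u/e_pT_p$.
Then $e^{-t}$ is a square norm on the normal bundle of $D_p$, and $\omega=-dd^c\log t$.
If $\Delta_p$ is the top self-intersection number of the conormal bundle of $D_p$, integration in $t$ gives
\begin{equation}\label{eq:horoball}
\vol\big(\Gamma'_p\backslash\{t>t_0\}\big)=\frac{\Delta_p}{n!\,t_0^n}.
\end{equation}

\begin{prop}\label{prop:count}
For $m=n$ and for $m=n+1$ we have
\[
\liminf_{k\to\infty}\frac{\dim S_{km,k}}{(km)^n\vol X'}\ge1-\mass(\mathcal R)-\mass(\mathcal H).
\]
\end{prop}

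\begin{proof}
Put $w=km$.
We will bound the codimension of the condition imposed by each $\Gamma'$-orbit of splittings and of cusps.

Fix a splitting.
The coefficient $F_I$ is homogeneous of degree $-w-|I|$ in $y$, where $|I|=\sum I_j$.
So it is a section over $Y'$ of $L^{w+|I|}\otimes E_I$, where $E_I=\bigotimes_j\Sym^{I_j}N_j^*$ is a flat unitary bundle.
This section is bounded, by the Cauchy estimates.
The cusp groups of $Y'$ are unipotent, so they act trivially on the $N_j$.
Hence $E_I$ extends as a flat unitary bundle to the toroidal compactification $\overline Y{}'$, and $F_I$ extends to a section which vanishes on the boundary.

Suppose that $d\ge1$.
The sum of $K_{\overline Y{}'}$ and the boundary is $(d+1)L$, up to a flat unitary line bundle.
So $F_I$ is a section of $K_{\overline Y{}'}\otimes L^{w+|I|-d-1}\otimes E'_I$, with $E'_I$ flat unitary of the same rank as $E_I$.
Since $L$ is nef and big, this bundle has no higher cohomology for $w>d+1$.
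This is the Kawamata--Viehweg theorem, whose $L^2$ proof (see \cite{Dem}) is unchanged by a flat unitary twist.
The real Chern classes of $E'_I$ vanish.
So, by the Riemann--Roch theorem, the space of sections has dimension
\[
\rank(E_I)\cdot P(w+|I|),
\]
where $P$ is a polynomial which does not depend on $I$ and has leading term $\vol Y'\cdot (w+|I|)^d$.
For $d=0$ the same holds with $P=1$.
The codimension of (E) for this splitting is therefore at most
\[
\sum_{\sum2^{-j}I_j<k}P(w+|I|)\prod_j\binom{I_j+c_j-1}{c_j-1}.
\]
Putting $I_j=w\mu_j$, we recognise $w^n$ times a Riemann sum for \eqref{eq:tube}, over $\Omega=\{\sum2^{-j}\mu_j<1/m\}$.
So the codimension is at most $w^n\vol(\Gamma'_\NN\backslash\mathcal R_\NN)+o(w^n)$.

Now fix a cusp.
As $L$ is trivial on $D_p$, the codimension of (C) is at most
\[
\sum_{0<j<Ae_pk}h^0(D_p,-jD_p)=\frac{\Delta_p(Ae_pk)^n}{n!}+o(k^n).
\]
By \eqref{eq:horoball} with $t_0=m/Ae_p$, this is at most $w^n\vol(\Gamma'_p\backslash\mathcal H_p)+o(w^n)$.
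We conclude by summing over the orbits and using \eqref{eq:mass} for $\Gamma'$.
\end{proof}

\section{Elements with small displacement}\label{sec:small}

To estimate the masses we need to know how many regions can contain a given point.
This section provides the tools, paying attention to how they depend on $n$.

A point $x$ defines a positive definite form $|v|_x^2=\langle v,v\rangle+2|\langle v,z\rangle|^2$ on $V$.
Let $\|\cdot\|_x$ be the operator norm.
A transvection of length $l$ through $x$ has singular values $e^l$, $e^{-l}$ and 1.
Hence, for $g\in U(n,1)$ and $M\in\End V$,
\begin{equation}\label{eq:norms}
\|g\|_x=e^{d(x,gx)},\qquad\|M\|_{x'}\le e^{2d(x,x')}\|M\|_x.
\end{equation}
Let $\cA_x$ be the set of all $a\in U(n,1)$ which project to $\Gamma$ and satisfy $\|a-1\|_x\le1/10$.
Let $\eta(x)$ be the minimum of $1/10$ and of the numbers $\|a-1\|_x$, where $a$ runs over all lifts of non-trivial elements of $\Gamma$.
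This is a positive $\Gamma$-invariant function.

\subsection{Elements close to the identity}

The following lemma comes from the classical commutator argument of Frobenius and Zassenhaus.

\begin{lemma}\label{lemma:zass}
For each $x$, one of the following holds.
\begin{itemize}
\item[(i)] There is a basis of $V$ made of common eigenvectors of $\cA_x$, in which at least $n-1$ of the vectors are positive and orthonormal.
\item[(ii)] All the elements of $\cA_x$ act as translations at one cusp.
\end{itemize}
\end{lemma}

\begin{proof}
Choose one lift in $\cA_x$ for each of the finitely many elements of $\Gamma$ which have one, and let $\Lambda$ be the group generated by these lifts.
For $a,b\in\cA_x$ we have
\[
\|[a,b]-1\|_x\le2\|a^{-1}\|_x\|b^{-1}\|_x\|a-1\|_x\|b-1\|_x\le\tfrac14\|b-1\|_x.
\]
The iterated commutators of the generators lie in the preimage of $\Gamma$ in $SU(n,1)$, which is discrete.
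So the long ones are trivial and $\Lambda$ is nilpotent.
Its image in $\Gamma$ is then elementary: it is finite, or it preserves a geodesic, or it fixes a cusp.

In the last case, the eigenvalues of the rotation part of $a\in\cA_x$ are quotients of eigenvalues of $a$, so they are within $2/9$ of 1.
Lemma \ref{lemma:cryst} gives (ii).

In the other two cases every element of $\Lambda$ is diagonalisable.
Suppose that $\Lambda$ is not abelian, and let $[a,b]\neq1$ be an iterated commutator of the generators of maximal length.
It is central and it has an eigenvalue $\xi\ne1$.
On the corresponding eigenspace $aba^{-1}=\xi b$, so $b$ has trace zero there.
This is impossible, because all the eigenvalues of $b$ are within $1/10$ of 1.
So $\Lambda$ is abelian.
If its image is finite, it has a negative eigenvector.
If it preserves a geodesic, no generator exchanges the endpoints, since it would have two opposite eigenvalues.
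So there are two null eigenvectors.
In both cases we obtain (i) by diagonalising on the orthogonal complement.
\end{proof}

\begin{lemma}\label{lemma:packing}
Consider a set of matrices in $U(n,1)$ with $\|\cdot\|_x\le e$, which project to distinct elements of $\Gamma$.
If it is contained in a complex affine subspace of $\End V$ of dimension $m$, then it has at most $(40/\eta(x))^{2m}$ elements.
\end{lemma}

\begin{proof}
Two of the matrices satisfy $\|g-h\|_x\ge e^{-1}\|g^{-1}h-1\|_x\ge\eta(x)/e$, and the set has diameter at most $2e$.
It is enough to compare volumes of balls in the subspace.
\end{proof}

\subsection{The thin part}

The \emph{core} of a non-trivial isometry is its fixed locus if it is elliptic, its axis if it is loxodromic, and its fixed point on the boundary if it is parabolic.
For a core $Z$, let $\Phi_Z^l$ be the map which moves each point outside $Z$ a distance $l$ directly away from $Z$.

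\begin{lemma}\label{lemma:flow}
Let $(E_i)$ and $(E'_i)$ be equivariant families of sets and let $(Z_i)$ be an equivariant family of cores.
If $\Phi^l_{Z_i}(E_i\setminus Z_i)\subset E'_i$ for all $i$, then
\[
\mass(E)\le(\cosh l)^{1-2n}\mass(E').
\]
\end{lemma}

\begin{proof}
The map $\Phi^l_{Z_i}$ is injective and commutes with $\Gamma_i$.
It is the outward normal flow of a family of convex hypersurfaces, which are boundaries of tubes or horospheres.
Since the curvature is at most $-1$, it expands each of the $2n-1$ directions tangent to these by at least $\cosh l$.
Now use \eqref{eq:mass}.
\end{proof}

The next estimate is of the same kind as the effective Kazhdan--Margulis theorem of \cite{GLM}.
What we need is that the constant is absolute and the exponent grows with $n$.

\begin{prop}\label{prop:thin}
Put $C_0=640$.
For $0<t<1/10$, the set where $\eta\le t$ has volume at most $(C_0t)^{n-1}\vol X$ in $X$.
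Consequently, for $s>0$ and $n\ge s+2$,
\begin{equation}\label{eq:moment}
\av\big(\eta^{-s}\mathbf 1_{\eta\le t}\big)\le2^{s+1}t^{-s}(C_0t)^{n-1}
\qquad\text{and}\qquad
\av(\eta^{-s})\le2^{s+2}C_0^s.
\end{equation}
\end{prop}

\begin{proof}
We can assume that $t\le1/40$.
For a core $Z$, let $E_Z(t)$ be the set of points $x$ such that some element of $\Gamma$ with core $Z$ has a lift $a$ with $\|a-1\|_x\le t$.
Define $l$ by $e^{2l}=1/(10t)$, so that $\cosh^2l\ge1/(40t)$.
By \eqref{eq:norms}, $\Phi_Z^l$ sends $E_Z(t)$ into $E_Z(1/10)$.

A point lies in at most $2^{n+2}$ of the sets $E_Z(1/10)$.
Indeed, in case (i) of Lemma \ref{lemma:zass} each fixed locus and each axis is determined by a subset of the basis, and in case (ii) there is only one core.
By Lemma \ref{lemma:flow}, the family $E_Z(t)$ has mass at most
\[
2^{n+2}(40t)^{n-1/2}\le(640t)^{n-1}.
\]
This family covers the set where $\eta\le t$.
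The first inequality in \eqref{eq:moment} follows by summing over the sets $2^{-i-1}t<\eta\le2^{-i}t$, and the second by taking $t=1/C_0$.
\end{proof}

\subsection{Cells of young elements}

Let $\cY_x$ be the set of young elements $g$ with $d(x,gx)\le1$.
Their rank can be as large as $n$, but they are close to matrices of bounded rank.

\begin{lemma}\label{lemma:cells}
There is an absolute constant $C_1\ge1$ such that $\cY_x$ can be divided into at most $C_1^n$ subsets, called \emph{cells}, with the following property.
If $g$ and $h$ are in the same cell and $a=g^{-1}h$, then both $a$ and $gag^{-1}$ belong to $\cA_x$.
\end{lemma}

\begin{proof}
By \eqref{eq:norms} it is enough to find cells of diameter at most $1/(10e^3)$ for $\|\cdot\|_x$.
Let $\sigma=1/(100e^3)$, take $g\in\cY_x$ and put $M=g-1$, so that $\|M\|_x\le4$.
At most $2\pi/\sigma$ eigenvalues of $M$ have modulus larger than $\sigma$.
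So there is a $g$-invariant positive definite subspace $U$, of codimension at most $1+2\pi/\sigma$, on which $\langle Mv,Mv\rangle\le\sigma^2\langle v,v\rangle$.
The vectors $v\in U$ with $\langle v,z\rangle=\langle Mv,z\rangle=0$ satisfy $|Mv|_x\le\sigma|v|_x$.

It follows that $M$ is within $\sigma$ of a matrix of norm at most 4 and rank at most $r=\lfloor3+2\pi/\sigma\rfloor$.
Such a matrix is a composition $V\to\C^r\to V$ of two maps of norm at most 4.
Each of the two maps lies in a ball in a normed space of real dimension $2r(n+1)$, and this ball has a $\sigma/8$-net with at most $(1+64/\sigma)^{2r(n+1)}$ points.
So $M$ is within $2\sigma$ of one of at most $C_1^n$ matrices, with $C_1$ absolute.
\end{proof}

The next two lemmas describe a cell in the two cases of Lemma \ref{lemma:zass}.

\begin{lemma}\label{lemma:commutator}
Suppose that (i) holds at $x$.
If $g$ is young and both $a$ and $a'=gag^{-1}$ belong to $\cA_x$, then $a'a^{-1}-1$ has rank at most $30$.
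\end{lemma}

\begin{proof}
Let $v_i$ be the positive orthonormal vectors of the common eigenbasis, and let $\lambda_i$ and $\lambda'_i$ be the eigenvalues of $a$ and $a'$ on them.
These have modulus 1.
Let $m$ be the number of indices with $\lambda_i\neq\lambda_i'$.
It is enough to prove that $m\le28$.

Choosing a subset $\Sigma$ of the eigenvalues at random, we find one such that at least $m/4$ indices satisfy $\lambda'_i\in\Sigma$ and $\lambda_i\notin\Sigma$.
Let $U$ be the span of the corresponding $v_i$.
Then $g^{-1}U$ is contained in the sum of the eigenspaces of $a$ with eigenvalue in $\Sigma$, so it is orthogonal to $U$.

Let $y$ be a negative vector fixed by $g$.
The Hermitian part of $1-g^{-1}$ on $y^\perp$ is positive semidefinite, with trace
\[
\sum(1-\cos2\pi\theta_i)\le2\pi\age(g)<7.
\]
On the other hand $\langle(1-g^{-1})v,v\rangle=\langle v,v\rangle$ for $v\in U$.
Hence $U\cap y^\perp$ has dimension at most 6, and $m/4\le\dim U\le7$.
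\end{proof}

\begin{lemma}\label{lemma:cuspcell}
Suppose that (ii) holds at $x$, for the cusp $p$, and consider a cell with at least two elements.
Then all its elements fix $p$, and their exponents are at least $1/A$.
If one of them has rank $c$, then the cell is contained in an affine subspace of $\End V$ of dimension at most $(c+1)^2$.
\end{lemma}

\begin{proof}
Let $g\ne h$ be in the cell.
Then $a=g^{-1}h$ and $gag^{-1}$ are both non-trivial translations at $p$.
Their only fixed points are $p$ and $gp$ respectively, so $gp=p$.
The bound on the exponents follows from Lemma \ref{lemma:cryst}.

Now regard $p$ as a null line in $V$.
The elements $g$ and $h$ fix it pointwise and induce the same map $R$ on $p^\perp/p$.
The images of $g-1$ and $h-1$ are contained in $p^\perp$ and both project onto the image of $R-1$.
So the image of $h-1$ is contained in $W=p+(g-1)V$.
Since $h$ is unitary, $h-1$ also vanishes on $W^\perp$.
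The endomorphisms with these two properties form a space of dimension $(\dim W)^2$.
\end{proof}

\section{Main theorem}\label{sec:mainthm}

In this section we will state the main theorem, reduce it to an estimate of the two masses in Proposition \ref{prop:count}, and then prove this estimate.

\subsection{Main theorem}\label{sec:main}

For a smooth projective variety $\widetilde X$ of dimension $n$, the volume of the canonical class is
\[
\Vol(K_{\widetilde X})=\limsup_{k\to\infty}\frac{n!\,h^0(\widetilde X,kK_{\widetilde X})}{k^n}.
\]
It is a birational invariant, and it is positive exactly when $\widetilde X$ is of general type.

\begin{theo}\label{thm:main}
There are absolute constants $N$ and $\kappa>0$ with the following property.
Let $n\ge N$, let $\Gamma$ be any lattice in $PU(n,1)$ and let $\widetilde X$ be a smooth projective model of $X=\Gamma\backslash\hc$.
Then $\widetilde X$ is of general type.
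More precisely, if $\chi(X)$ is the orbifold Euler characteristic, then
\[
(1-e^{-\kappa n})\,(n+1)^{n-1}|\chi(X)|\le\Vol(K_{\widetilde X})\le(n+1)^{n-1}|\chi(X)|.
\]
\end{theo}

\begin{cor}\label{cor:main}
Let $n\ge N$.
\begin{itemize}
\item No uniruled variety of dimension $n$ is birational to a quotient of $\hc$ by a lattice.
This applies to spaces of configurations of points in projective space, to complements of hyperplane arrangements, to moduli spaces of projective hypersurfaces, and to their quotients by finite groups.
\item If a discrete subgroup of $U(n,1)$ projects onto a lattice, then its algebra of automorphic forms is not a polynomial algebra.
\end{itemize}
\end{cor}

\begin{proof}
A variety of general type is not uniruled, and the varieties in the first point are unirational.
In the second point, the projective spectrum of the algebra is birational to $X$.
For a polynomial algebra it would be a weighted projective space, which is rational.
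\end{proof}

\begin{rk}
The examples in \cite{ACT} show that $N\ge11$.
All the constants in our proof are effective, but the value of $N$ that they give is enormous, and we do not determine the optimal one.
The theorem does not rule out non-arithmetic lattices in large dimension.
It says that they cannot be found by uniformising a uniruled variety.
\end{rk}

The theorem will follow from the next proposition.

\begin{prop}\label{prop:masses}
There are absolute constants $N$ and $\kappa>0$ such that, for every $n\ge N$ and every lattice in $PU(n,1)$,
\[
\mass(\mathcal R)+\mass(\mathcal H)\le e^{-\kappa n}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:count} and \ref{prop:masses}, $S_{k_0n,k_0}$ contains a non-zero form $F$ for every large $k_0$.
Since $L$ is big, we can choose such a $k_0$ and sections $b_1,\dots,b_{|G|}$ of $k_0L$ so that the ratios $b_i/b_1$ are a basis of $\C(X')$ over $\C(X')^G$.
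By \eqref{eq:mult}, the forms $f_i=Fb_i$ belong to $S_{k_0(n+1),k_0}$.
Consider the linear map which sends $s\in S_{k(n+1),k}$ to
\[
\Big(\sum_{\gamma\in G}\gamma^*(f_is)\Big)_{i=1,\dots,|G|}.
\]
It is injective, because the trace form of the extension $\C(X')/\C(X')^G$ is non-degenerate.
By \eqref{eq:mult} and Proposition \ref{prop:extension}, each component is a holomorphic $(k+k_0)$-canonical form on $\widetilde X$.
So
\[
h^0(\widetilde X,(k+k_0)K_{\widetilde X})\ge\frac{\dim S_{k(n+1),k}}{|G|}.
\]
Since $\vol X'=|G|\vol X$, Propositions \ref{prop:count} and \ref{prop:masses} now give
\[
\Vol(K_{\widetilde X})\ge(1-e^{-\kappa n})(n+1)^n\,n!\,\vol X.
\]
In the other direction, $\overline X{}'$ dominates $\widetilde X$ with degree $|G|$, so
\[
|G|\Vol(K_{\widetilde X})\le\Vol(K_{\overline X{}'})\le(n+1)^nL^n=(n+1)^n\,n!\,\vol X'.
\]
We conclude by \eqref{eq:GB}.
\end{proof}

It remains to prove Proposition \ref{prop:masses}.
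We will choose an absolute constant $0<\theta_0\le1/A$ in Section \ref{sec:deep}.
We call a young element \emph{deep} if it has an exponent smaller than $\theta_0$, and \emph{shallow} otherwise.
The next three subsections show that the cusps, the splittings of deep elements and the splittings of shallow elements each contribute a mass which decays exponentially in $n$, uniformly in $\Gamma$.
Together they prove the proposition.
From now on $n$ is larger than a suitable absolute constant.

\subsection{The cusps}

Let $a$ be the unipotent lift of the vertical translation by $T_p$.
In Siegel coordinates $a-1$ has a single non-zero entry, and one finds $\|a-1\|_x=T_p/u(x)$.
By Lemma \ref{lemma:zass}, the horoballs $\{u\ge10T_p\}$ at different cusps are therefore disjoint.
So this family has mass at most 1.
Comparing with $\mathcal H_p$ by means of \eqref{eq:horoball}, we get
\begin{equation}\label{eq:cuspmass}
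\mass(\mathcal H)\le\Big(\frac{40\pi A}{n}\Big)^n.
\end{equation}

\subsection{The deep elements}\label{sec:deep}

These elements can have any rank and any order, and we have little control on how many of them lie in $\cY_x$.
We will show that they fall into few commuting families, and that a commuting family has few splittings.

\begin{lemma}\label{lemma:families}
Let $\theta_0\le1/A$, and let $Q(x)$ be the least number of sets of pairwise commuting matrices needed to cover the deep elements of $\cY_x$.
There is an absolute constant $C_2\ge1$, which does not depend on $\theta_0$, such that $\av(Q)\le C_2^n$.
\end{lemma}

\begin{proof}
In case (ii) of Lemma \ref{lemma:zass}, a cell which contains a deep element contains nothing else, by Lemma \ref{lemma:cuspcell}.
So suppose that (i) holds, and fix a cell and an element $g$ in it.
For $h$ in the cell put
\[
a_h=g^{-1}h,\qquad k_h=ga_hg^{-1}a_h^{-1}.
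\]
All the matrices $a_h$ and $ga_hg^{-1}$ lie in $\cA_x$, so they commute with each other.
If $k_h=k_{h'}$, it follows that $b=a_{h'}^{-1}a_h$ commutes with $g$.
It also commutes with $a_{h'}$, hence with $h'$.
Therefore $h=h'b$ commutes with $h'$.

So we only have to count the values of $k_h$.
By Lemma \ref{lemma:commutator}, these matrices are diagonal in the common eigenbasis, with at most 30 entries different from 1.
Hence they lie in at most $(n+1)^{30}$ affine subspaces of dimension 30.
For $n\ge60$, the quotient of two of them has the eigenvalue 1, so distinct ones project to distinct elements of $\Gamma$.
Lemmas \ref{lemma:packing} and \ref{lemma:cells} give
\[
Q(x)\le C_1^n\,(n+1)^{30}\,(40/\eta(x))^{60},
\]
and we conclude by \eqref{eq:moment}.
\end{proof}

\begin{prop}\label{prop:deep}
The absolute constant $\theta_0\le1/A$ can be chosen so that the regions $\mathcal R_\NN$, for $\NN$ the splitting of a deep element, have mass at most $2^{-n}$ for all large $n$.
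\end{prop}

\begin{proof}
Fix the rank $c$.
To a splitting of rank $c$ we associate the box
\[
\mathcal B_\NN=\Big\{x\colon\frac{c_j}{50c}<2^{-j}\mu_j(x)\le\frac{c_j}{25c}\ \text{ for all }j\in J\Big\}.
\]
We will first compare $\mathcal R_\NN$ with $\mathcal B_\NN$ and then bound the overlap of the boxes.

\paragraph{The volumes.}
Put $\Lambda=\frac1c\sum c_j2^j$ and $j_*=\max J$.
We have $\sum c_j2^{-j}<1$ because the element is young, so $\Lambda\ge c$ by the inequality between the arithmetic and harmonic means.
We also have $c\Lambda\ge2^{j_*}>1/\theta_0$ because the element is deep.
Hence $\Lambda\ge\theta_0^{-1/2}$.

On $\mathcal R_\NN$ we have $\sum\mu_j\le2^{j_*}/n\le c\Lambda/n$, while on $\mathcal B_\NN$ we have $\sum\mu_j\ge\Lambda/50$.
In the variables $s_j=2^{-j}\mu_j$, the integral of $\prod s_j^{c_j-1}/(c_j-1)!$ is $n^{-c}/c!$ over the simplex which defines $\mathcal R_\NN$.
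Over the box which defines $\mathcal B_\NN$ it is
\[
\prod_j\frac{1-2^{-c_j}}{c_j!}\Big(\frac{c_j}{25c}\Big)^{c_j}\ge\Big(\frac1{50c}\Big)^c.
\]
Using \eqref{eq:tube} and $c^c/c!\le e^c$, we get
\begin{equation}\label{eq:ratio}
\frac{\vol(\Gamma'_\NN\backslash\mathcal R_\NN)}{\vol(\Gamma'_\NN\backslash\mathcal B_\NN)}
\le\Big(\frac{50e}{n}\Big)^c\Big(50\Big(\sqrt{\theta_0}+\frac cn\Big)\Big)^{n-c}.
\end{equation}

\paragraph{The overlap.}
Suppose that $x\in\mathcal B_\NN$ and that $\NN$ is the splitting of the deep element $g$.
Since $1+4\pi/25<\cosh1$, equation \eqref{eq:displacement} shows that $g\in\cY_x$.
So $g$ belongs to one of the $Q(x)$ commuting families.

Such a family generates a finite abelian group.
Hence it is diagonal in an orthogonal basis made of one negative vector, which it fixes, and $n$ positive vectors.
The spaces $N_j$ then define a partition of a set of $c$ of these $n$ vectors.
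This \emph{unlabelled} partition determines $\NN$, given that $x\in\mathcal B_\NN$.
Indeed, for each part we know its size $c_j$ and the value $\mu_j(x)$, and only one integer $j$ satisfies the inequalities which define the box.

Let $B_c$ be the number of partitions of a set with $c$ elements.
From the generating function $\sum B_ct^c/c!=\exp(e^t-1)$ we get, for every $t>0$,
\[
\binom ncB_c\le n^c\,t^{-c}\exp(e^t).
\]
So $x$ lies in at most $Q(x)\,n^ct^{-c}\exp(e^t)$ boxes of rank $c$.

\paragraph{The constants.}
By \eqref{eq:ratio} and Lemma \ref{lemma:families}, the regions $\mathcal R_\NN$ of the deep elements of rank $c$ have mass at most
\[
C_2^n\,\exp(e^t)\,\Big(\frac{50e}{t}\Big)^c\Big(50\Big(\sqrt{\theta_0}+\frac cn\Big)\Big)^{n-c}.
\]
Choose $b>0$ with $(100b)^{1/2}\le1/(4C_2)$ and put $\theta_0=\min(b^2,1/A)$.
Then choose $t\ge50e$ with $100\,(50e/t)^b\le1/(4C_2)$.
If $c\le bn$, the product of the last two factors is at most $(100b)^{n/2}$.
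If $c>bn$, it is at most $(50e/t)^{bn}100^n$.
In both cases it is at most $(4C_2)^{-n}$.
Summing over $c$, the mass is at most $n\exp(e^t)\,4^{-n}$, and $t$ is absolute.
\end{proof}

\subsection{The shallow elements}

A shallow element has rank at most $c_0=\lceil1/\theta_0\rceil$, which is now an absolute constant.
Here enlarging the regions only gains an exponential factor with a small rate, so the bound $C_1^n$ on the number of cells is too weak.
We will replace it by a polynomial bound, using the polynomial method known from the theory of spherical codes (see \cite{DGS}).

\begin{lemma}\label{lemma:shallow}
There are absolute constants $0<\delta\le1$ and $C_3$ such that, for all large $n$, the number $M(x)$ of shallow elements $g$ with $d(x,gx)\le\delta$ satisfies $\av(M)\le n^{C_3}$.
\end{lemma}

\begin{proof}
Put $\eta_0=1/(2C_0C_1)$.
We treat separately the points where $\eta\le\eta_0$ and those where $\eta>\eta_0$.

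\paragraph{The thin points.}
Consider the shallow elements in one cell, and fix one of them, $g$.
In case (i) of Lemma \ref{lemma:zass}, the matrices $g^{-1}h$ are diagonal in the common eigenbasis, with at most $2c_0$ entries different from 1.
So the elements $h$ lie in at most $(n+1)^{2c_0}$ affine subspaces of dimension $2c_0$.
In case (ii), they lie in one affine subspace of dimension at most $(c_0+1)^2$, by Lemma \ref{lemma:cuspcell}.
With $s=2(c_0+1)^2$, Lemmas \ref{lemma:packing} and \ref{lemma:cells} give, for any $\delta\le1$,
\[
M(x)\le C_1^n\,(n+1)^{2c_0}\,(40/\eta(x))^s.
\]
By \eqref{eq:moment} and the choice of $\eta_0$, the average of $M\,\mathbf 1_{\eta\le\eta_0}$ is at most an absolute constant times $(n+1)^{2c_0}2^{-n}$.

\paragraph{The thick points.}
Fix an integer $m\ge(40/\eta_0)^{8c_0^2}$ and put $\delta=1/(2m)$.
Suppose that $\eta(x)>\eta_0$, let $g$ and $h$ be two of the elements counted by $M(x)$, and put $a=g^{-1}h$.
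The space $W=(g-1)V+(h-1)V$ has dimension at most $2c_0$.
For every $i$, the matrix $a^i-1$ has image in $W$ and vanishes on $W^\perp$.
So the powers of $a$ lie in an affine subspace of dimension at most $4c_0^2$.

The powers $1,a,\dots,a^m$ move $x$ by at most $2m\delta=1$.
By Lemma \ref{lemma:packing}, two of them project to the same element of $\Gamma$.
So $a^i$ is scalar for some $1\le i\le m$, and in fact $a^i=1$ as soon as $n\ge2c_0$.
It follows that $\tr(a-1)$ is a sum of at most $2c_0$ terms $\xi-1$, with $\xi^{m!}=1$.
Such sums form a finite set $\Sigma$, which depends neither on $n$ nor on $\Gamma$.
Moreover, $\tr(a-1)=0$ only if $a=1$.

To each element $g$ counted by $M(x)$ we associate the polynomial function on $\End V$
\[
f_g(H)=\prod_{\sigma\in\Sigma\setminus\{0\}}\big(\tr(g^{-1}H-1)-\sigma\big).
\]
We have $f_g(g)\neq0$, and $f_g(h)=0$ for each of the other elements $h$.
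So these polynomials are linearly independent.
They have degree at most $|\Sigma|$ in $(n+1)^2$ variables, and therefore
\[
M(x)\le\big((n+1)^2+1\big)^{|\Sigma|}.
\]
Adding the two contributions proves the lemma.
\end{proof}

\begin{prop}\label{prop:shallow}
For all large $n$, the regions $\mathcal R_\NN$, for $\NN$ the splitting of a shallow element, have mass at most $n^{C_3}\cosh(\delta/4)^{1-2n}$.
\end{prop}

\begin{proof}
For $g$ shallow, put $E_g=\{x\colon d(x,gx)\le\delta/2\}$ and $E'_g=\{x\colon d(x,gx)\le\delta\}$.
If $\NN$ is the splitting of $g$, then \eqref{eq:displacement} gives $\cosh d(x,gx)\le1+4\pi/n$ on $\mathcal R_\NN$.
So $\mathcal R_\NN\subset E_g$ when $n$ is larger than an absolute constant, and the mass we want is at most $\mass(E)$.

Moving a point by $\delta/4$ increases its displacement by at most $\delta/2$.
So we can apply Lemma \ref{lemma:flow}, with $l=\delta/4$ and with the fixed locus of $g$ as core.
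Since $\mass(E')=\av(M)$, the result follows from Lemma \ref{lemma:shallow}.
\end{proof}

Every young element is deep or shallow.
So \eqref{eq:cuspmass} and Propositions \ref{prop:deep} and \ref{prop:shallow} give, for all large $n$ and every lattice,
\[
\mass(\mathcal R)+\mass(\mathcal H)\le\Big(\frac{40\pi A}{n}\Big)^n+2^{-n}+n^{C_3}\cosh(\delta/4)^{1-2n}.
\]
This proves Proposition \ref{prop:masses} and completes the proof of Theorem \ref{thm:main}.

\end{document}
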